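\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bD}{\bar D}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\sfp}{\mathsf{p}}

\begin{document}
\title[Stability of dark line solitons for DS-II]{Nonlinear stability of dark line solitons for the Davey--Stewartson II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

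\begin{abstract}
The defocusing Davey--Stewartson II equation describes the modulation of a wave train in shallow water. We prove that its dark line solitons, of every depth and every direction, are nonlinearly stable on $\R^2$. If the initial perturbation is small in $L^2\cap L^1_xL^2_y$, where $x$ is the coordinate normal to the crest, then the solution is global and stays close in $L^2(\R^2)$ to a soliton with modulated phase and position. The uniform wave train is stable in the same sense.

Neither the mass nor the Hamiltonian controls the perturbation. We use a Darboux transformation to construct two Jost solutions of the perturbed Dirac operator, and we show that a combination of their energy densities is a sum of squares up to a divergence. The integral of this sum of squares is conserved.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
The defocusing Davey--Stewartson II (DS-II) equation
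\begin{equation}\label{eq:DS}
i\pd_tq+\pd_x^2q-\pd_y^2q+\Phi q=0\,,\qquad
\Delta\Phi=-2(\pd_x^2-\pd_y^2)|q|^2
\end{equation}
governs the envelope $q(t,x,y)\in\C$ of a packet of gravity waves in shallow water. The real function $\Phi$ accounts for the mean flow. See \cite{DS} for the derivation and \cite{KS} for a survey. For solutions that vanish at infinity, the Cauchy problem was studied in \cite{GS} and, by inverse scattering, in \cite{Sung,Perry,NRT}. In particular, every solution with data in $L^2(\R^2)$ is global and scatters \cite{NRT}.

Solitons appear when $|q|\to1$ at infinity. Let $\kappa\in(-1,1)$, $m=\sqrt{1-\kappa^2}$ and $\vartheta\in\R$. Then
\begin{equation}\label{eq:soliton}
q=Q(x\cos\vartheta+y\sin\vartheta-2\kappa t\cos2\vartheta)\,,\qquad
Q(x)=i\kappa+m\tanh mx\,,
\end{equation}
solves \eqref{eq:DS} with $\Phi=2(1-|q|^2)\cos2\vartheta$. We call \eqref{eq:soliton} a dark line soliton. It is called black if $\kappa=0$, in which case $q$ vanishes on the crest. Like the line solitons of the KP-II equation, these waves are the building blocks of resonant webs. See e.g.\ \cite{AF,BKM}.

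In one space dimension, $Q$ is the dark soliton of the Gross--Pitaevskii equation, and its orbital stability is known \cite{Lin,BGSS,GZ}. For the two-dimensional Gross--Pitaevskii equation it is transversely unstable \cite{KuT,RT}. One expects the opposite for \eqref{eq:DS}, whose long wave limit is of KP-II type. However, the Hamiltonian of \eqref{eq:DS} is strongly indefinite, the renormalized mass $\int(|q|^2-1)$ has no sign, and the nonlinearity is $L^2$-critical. To our knowledge, neither the nonlinear stability of \eqref{eq:soliton} under non-planar perturbations nor the global existence of such perturbed solutions has been established.

More is known for the KP-II equation. Its line solitons were proved to be stable on a cylinder in \cite{MT}, by the Miura transformation method of \cite{MV}, and on the plane in \cite{Miz15,Miz18}. A B\"acklund transformation on the plane was studied in \cite{Pom}. Darboux transformations have given linear stability results for elastic $2$-line solitons \cite{Miz24}, for line solitons of the 2D Toda lattice \cite{MizToda} and for Y-solitons \cite{Miz26}.

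In this paper, we prove that \eqref{eq:soliton} is nonlinearly stable on $\R^2$ for all $\kappa$ and $\vartheta$. Our starting point is the method of Mizumachi \cite{Miz26}. There a Darboux transformation splits a linear problem on a soliton into two parts: a problem with constant coefficients, and an ordinary differential equation in $x$ which is solved on each line $y=\mathrm{const}$ under secular conditions. We apply this splitting to the Dirac operator in the Lax pair of \eqref{eq:DS}. It yields Jost solutions $\psi$ of the perturbed operator that have no zeros, so that $\log\psi$ can serve as a Miura variable.

The passage to the nonlinear problem rests on a pointwise identity (Lemma~\ref{lem:squares}). We take two Jost solutions whose growth rates along the crest lie on opposite sides of that of the bound state. The difference of their arguments is a kink of height $\pi$. A suitable combination of their energy densities is then a sum of squares plus a divergence, and the squares measure the distance from a modulated soliton. Spectral parameters that interlace with the eigenvalues were used for KdV multisolitons in \cite{KV}, and energies built from Jost solutions were used for the one-dimensional Gross--Pitaevskii equation in \cite{KL}. Completing squares by means of null Lagrangians goes back to Bogomolny \cite{Bog}; see also \cite{JK}.

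The paper is arranged as follows. Section~\ref{sec:Jost} collects explicit formulas for the Jost solutions of the soliton and ends with the main theorems. In Section~\ref{sec:Darboux}, we construct Jost solutions for the perturbed initial data, and in Section~\ref{sec:time} we propagate them in time. The conserved quantity is introduced in Section~\ref{sec:conserved}. In Section~\ref{sec:modulation}, we show that it controls the modulations. The proofs of the main theorems, including global existence, are completed in Section~\ref{sec:proof}. Two appendices contain the computations for the Lax pair and the local theory.

\section{Jost solutions of a dark line soliton}
\label{sec:Jost}
We rotate the coordinates so that the crest of \eqref{eq:soliton} is parallel to the $y$-axis. Then \eqref{eq:DS} becomes
\begin{gather}\label{eq:DSP}
i\pd_tq+Pq+\Phi q=0\,,\qquad \Delta\Phi=-2P|q|^2\,,\\ \notag
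P=\beta(\pd_x^2-\pd_y^2)+2\beta'\pd_x\pd_y\,,\qquad \beta=\cos2\vartheta\,,\quad \beta^2+\beta'^2=1\,,
\end{gather}
and the soliton becomes $q_*(t,x)=Q(x-vt)$ with $v=2\beta\kappa$. Note that
\begin{equation}\label{eq:Q}
Q'=1-|Q|^2=m^2\sech^2mx\,,\qquad Q''=-(Q+\bar Q)Q'\,.
\end{equation}
Let
$$D=\pd_x+i\pd_y\,,\qquad \bD=\pd_x-i\pd_y\,,\qquad a=\tfrac12(-\beta'+i\beta)\,,$$
so that $iP=a\bD^2-\bar aD^2$. We write $\|\cdot\|$ for the $L^2$-norm and $H^\infty=\bigcap_nH^n(\R^2)$. By the Plancherel theorem, $\|Df\|=\|\nabla f\|$ if $\nabla f\in L^2$, and $f\in H^1$ if $f,Df\in L^2$. Constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $\kappa$.

We consider solutions $q=q_*+g$ whose mean flow is that of the soliton up to a decaying term. That is,
\begin{equation}\label{eq:U}
i\Phi=aU-\bar a\bar U\,,\qquad U=2(1-|q_*|^2)-2\bD D^{-1}(|q|^2-|q_*|^2)\,,
\end{equation}
where $\bD D^{-1}$ is a Fourier multiplier of modulus one. Then $DU=-2\bD|q|^2$, and \eqref{eq:DSP} reads
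\begin{equation}\label{eq:g}
i\pd_tg+Pg+2\beta(1-|q_*|^2)g=2(q_*+g)P\Delta^{-1}\bigl(2\Re(\bar q_*g)+|g|^2\bigr)\,.
\end{equation}
The Lax pair is the real-linear system
\begin{gather}
\label{eq:Dirac} D\psi=q\bar\psi\,,\\
\label{eq:B} \pd_t\psi=\mB\psi:=a(\bD^2\psi+U\psi)+\bar a\bigl(qD\bar\psi-(Dq)\bar\psi\bigr)\,.
\end{gather}
For $k=k_R+ik_I$ with $|k|=1$, let $k\cdot\bx=k_Rx+k_Iy$ and
$$\mu_k(x)=i\bigl(\bar k-Q(x)\bigr)\,,\qquad
\Psi_k=\mu_k(x-vt)\,e^{k\cdot\bx+\omega_kt}\,,\qquad \omega_k=2\Re(a\bar k^2)\,.$$

\begin{lemma}\label{lem:Jost}
The function $\Psi_k$ solves \eqref{eq:Dirac} and \eqref{eq:B} with $q=q_*$.
\end{lemma}
The proof is given in Appendix~\ref{ap:Lax}. Equation \eqref{eq:Dirac} with $q=Q$ also has the bound state $ie^{-\kappa y}\sech mx$. We choose two values of $k$ whose imaginary parts lie on opposite sides of $-\kappa$. Fix $\gamma\in(0,\pi/2)$ with $\sin\gamma>|\kappa|$, or equivalently $\cos\gamma<m$, and let
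$$k_1=e^{-i\gamma}\,,\qquad k_2=e^{i\gamma}\,,\qquad b=-\frac{\kappa}{\sin\gamma}\in(-1,1)\,.$$
Writing $\mu_j=\mu_{k_j}$, we have
\begin{equation}\label{eq:muj}
\mu_j=d_j+i\zeta\,,\quad d_1=\kappa-\sin\gamma<0<d_2=\kappa+\sin\gamma\,,\quad \zeta=\cos\gamma-m\tanh mx\,.
\end{equation}
In particular, $|\mu_j|$ is bounded from above and below.

Now let $\psi_1$ and $\psi_2$ be any two solutions of \eqref{eq:Dirac} without zeros. We define
\begin{equation}\label{eq:Miura}
\left\{\begin{gathered}
F_j=\log\psi_j-k_j\cdot\bx\,,\qquad \theta_j=\Im F_j\,,\qquad p=qe^{-i(\theta_1+\theta_2)}\,,\\
Z=S+i\Theta=F_1-F_2-i\gamma\,,\qquad s=\sin(\Theta+\gamma)\,,\quad c=\cos(\Theta+\gamma)\,,
\end{gathered}\right.
\end{equation}
with $S$ and $\Theta$ real. Since $D\log\psi_j=qe^{-2i\theta_j}$,
\begin{equation}\label{eq:DF}
DF_1=k_1(pe^{-i\Theta}-1)\,,\quad DF_2=k_2(pe^{i\Theta}-1)\,,\quad DZ=2i(\sin\gamma-sp)\,.
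\end{equation}
For $\Theta\in[0,\pi]$, we introduce the functions
\begin{equation}\label{eq:RJ}
\left\{\begin{gathered}
R=\sqrt{c^2+(1-b^2)s^2}\,,\qquad \Lambda=2R\sin\Theta\,,\qquad J=\frac{1-b^2}{2R(R-c)}\,,\\
\sfp=\cos\Theta+ib\sin\Theta-sJ\Lambda\,.
\end{gathered}\right.
\end{equation}
On $[0,\pi]$, $s$ vanishes only at $\Theta=\pi-\gamma$, where $c=-1$. Hence $R-c>0$, and all these functions are smooth. From $(1-b^2)s^2=R^2-c^2$ and $\sin\gamma=s\cos\Theta-c\sin\Theta$, we obtain
\begin{gather}
\label{eq:J} s^2J=\frac{R+c}{2R}\,,\qquad J(1-s^2J)=\frac{1-b^2}{4R^2}\,,\\
\label{eq:V} V:=2i(\sin\gamma-s\sfp)=2bs\sin\Theta+i\Lambda\,.
\end{gather}
The next lemma expresses the soliton in these variables.

\begin{lemma}\label{lem:profile}
The branches of $\log\mu_j$ can be chosen so that $\Theta_*=\Im(\log\mu_1-\log\mu_2)-\gamma$ is an increasing diffeomorphism of $\R$ onto $(0,\pi)$. For $q=Q$ and $\psi_j=\mu_je^{k_j\cdot\bx}$, we have
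$$\Theta_*'=\Lambda(\Theta_*)\,,\qquad p=\sfp(\Theta_*)\,.$$
Moreover, there are Lipschitz functions $\mathsf Q$ and $\mathsf F$ on $[0,\pi]$, smooth on $(0,\pi)$, such that $Q=\mathsf Q(\Theta_*)$ and $\log\mu_1=\mathsf F(\Theta_*)$.
\end{lemma}
\begin{proof}
Let $N=|\mu_1\mu_2|$. By the definition of $\mu_j$,
\begin{gather*}
Ne^{i\Theta_*}=e^{-i\gamma}\mu_1\bar\mu_2=e^{i\gamma}-2\Re Q+e^{-i\gamma}|Q|^2\,,\\
Np=Q\bar\mu_1\bar\mu_2=-Q+2|Q|^2\cos\gamma-|Q|^2\bar Q\,.
\end{gather*}
The imaginary parts give $N\sin\Theta_*=Q'\sin\gamma>0$ and $\Im p=b\sin\Theta_*$. Since $N\cos\Theta_*\to2(\cos\gamma\pm m)$ as $x\to\mp\infty$ and $\cos\gamma<m$, we can arrange that $\Theta_*\in(0,\pi)$, $\Theta_*(-\infty)=0$ and $\Theta_*(\infty)=\pi$.

By \eqref{eq:muj}, we have $Nc=\zeta^2+d_1d_2$, $Ns=2\zeta\sin\gamma$ and $(1-b^2)\sin^2\gamma=-d_1d_2$. Hence $NR=\zeta^2-d_1d_2$. Using $\zeta'=-Q'$, we find
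$$\Theta_*'=Q'\Bigl(\frac{d_2}{|\mu_2|^2}-\frac{d_1}{|\mu_1|^2}\Bigr)
=\frac{2Q'(\zeta^2-d_1d_2)\sin\gamma}{N^2}=\Lambda(\Theta_*)\,.$$
On the other hand, $\Theta_*'=\Im DZ=2(\sin\gamma-s\Re p)$ by \eqref{eq:DF}. A comparison with \eqref{eq:V} shows that $s\Re(p-\sfp)=0$. As $s$ vanishes at only one point, $p=\sfp(\Theta_*)$. Finally, $Q'/\Theta_*'=N/(2R\sin\gamma)$ and $(\log\mu_1)'/\Theta_*'=-iQ'/(\mu_1\Theta_*')$ are bounded.
\end{proof}

We are now ready to state the main results. Let $\mY$ be the Banach space with the norm
$$\|g\|_\mY=\|g\|_{L^2(\R^2)}+\int_\R\|g(x,\cdot)\|_{L^2(\R_y)}\,dx\,.$$

\begin{theorem}\label{thm:main}
Let $\kappa\in(-1,1)$. There exist positive constants $\eps_0$ and $C$, depending only on $\kappa$, with the following property. If $\|g_0\|_\mY\le\eps_0$, then \eqref{eq:g} has a unique solution
$g\in C(\R;L^2)\cap L^4_{loc}(\R;L^4)$ with $g(0)=g_0$. For every $t\in\R$, there exist real functions $\varphi\in H^1_{loc}(\R^2)$ and $X\in H^1_{loc}(\R)$ such that $q=q_*+g$ satisfies
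\begin{equation}\label{eq:main}
\bigl\|q(t,x,y)-e^{i\varphi(x,y)}Q(x-X(y))\bigr\|_{L^2(\R^2)}
+\|\nabla\varphi\|_{L^2(\R^2)}+\|X'\|_{L^2(\R)}\le C\|g_0\|_\mY\,.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:plane}
Let $q_*\equiv1$. If $\|g_0\|_\mY$ is sufficiently small, then \eqref{eq:g} has a unique solution in the same class with $g(0)=g_0$. For every $t\in\R$, there exists a real $\varphi\in H^1_{loc}(\R^2)$ such that
$\|q(t)-e^{i\varphi}\|+\|\nabla\varphi\|\le C\|g_0\|_\mY$, where $C$ is an absolute constant.
\end{theorem}

\begin{remark}
We have $\|g_0\|_\mY\le C_\epsilon\|(1+|x|)^{1/2+\epsilon}g_0\|$ for $\epsilon>0$. No smoothness, no weight along the crest and no orthogonality condition is required. The black soliton is included, and the constants do not depend on the direction $\vartheta$.
\end{remark}
\begin{remark}
We do not prove asymptotic stability, and we do not treat Y-shaped or other multi-line solitons of \eqref{eq:DS}. We also do not know whether smallness in $L^2$ alone is sufficient.
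\end{remark}

\section{Darboux transformations and Jost solutions of perturbed solitons}
\label{sec:Darboux}
Let $k\in\{k_1,k_2\}$ and $q=q_*(t)+g$ with $g\in H^\infty$. By a \emph{Jost solution for $q$} we mean a solution of \eqref{eq:Dirac} of the form
\begin{equation}\label{eq:Jostdef}
\psi=\Psi_k(t)e^{\nu}\,,\qquad \nu=\sigma+iw\,,\qquad w\in H^\infty\,,\quad\nabla\sigma\in H^\infty\,,
\end{equation}
with $\sigma$ and $w$ real. In this section we construct Jost solutions at $t=0$. With $B=Q\bar\mu_k/\mu_k$, equation \eqref{eq:Dirac} for \eqref{eq:Jostdef} is
\begin{equation}\label{eq:nu}
D\nu+2iBw=B(e^{-2iw}-1+2iw)+g\,\frac{\bar\mu_k}{\mu_k}\,e^{-2iw}\,.
\end{equation}
We first invert the left hand side.

\begin{lemma}\label{lem:linear}
There is a real-linear map $f\mapsto\nu$ from $\mY$ to $H^1_{loc}(\R^2)$ modulo real constants such that
$D\nu+2iB\Im\nu=f$ and $\|\nabla\nu\|+\|\Im\nu\|\lesssim\|f\|_\mY$.
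\end{lemma}
\begin{proof}
Let $\mL u=(D+k)u-Q\bar u$. Since $\mL\mu_k=0$, we have $\mL(\mu_k\nu)=\mu_k(D\nu+2iB\Im\nu)$. Thus we have to solve $\mL(\mu_k\nu)=\tilde f:=\mu_kf$.

Let $\chi_\pm(x)=e^{\pm k_Rx}\sech mx$. Both functions decay exponentially because $0<k_R=\cos\gamma<m$. For real functions $h(x,y)$, $u(x,y)$ and $\alpha(y)$, it follows from \eqref{eq:Q} that
\begin{align}
\label{eq:D1} \mL\bigl[i(\bD+\bar k-Q)h\bigr]&=i(\Delta+2k\cdot\nabla)h\,,\\
\label{eq:D2} \mL u&=\chi_+^{-1}\pd_x(\chi_+u)+i(\pd_y+k_I-\kappa)u\,,\\
\label{eq:D3} \mL(i\alpha\chi_-)&=-\bigl(\alpha'+(k_I+\kappa)\alpha\bigr)\chi_-\,.
\end{align}
Identity \eqref{eq:D1} is the Darboux transformation which removes the soliton. We choose $\alpha$, $u$ and $h$ in this order.

Let $f_0(y)=\int\chi_+\Re\tilde f\,dx\big/\int\chi_+\chi_-\,dx$. Since $k_I+\kappa\ne0$, the equation $\alpha'+(k_I+\kappa)\alpha=-f_0$ has a unique solution in $H^1(\R)$, and $\|\alpha\|\lesssim\|f\|$.

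The function $f_1=\Re\tilde f-f_0\chi_-$ satisfies the secular condition $\int\chi_+f_1\,dx=0$ for a.e.\ $y$. Hence we can define
$$u=\frac1{\chi_+(x)}\int_{-\infty}^x\chi_+f_1\,dx'=-\frac1{\chi_+(x)}\int_x^\infty\chi_+f_1\,dx'\,.$$
We use the first expression for $x\le0$ and the second for $x\ge0$. In both cases the kernel is bounded by $2e^{-(m-k_R)|x-x'|}$. Therefore $\|u\|_\mY\lesssim\|f\|_\mY$.

By \eqref{eq:D2} and \eqref{eq:D3}, $\mL(u+i\alpha\chi_-)$ has the same real part as $\tilde f$. It remains to solve
$$(\Delta+2k\cdot\nabla)h=f_2-\pd_yu\,,\qquad f_2=\Im\tilde f-(k_I-\kappa)u\in\mY\,.$$
Let $\rho=(\xi,\eta)$ be the Fourier variable. We define $\nabla h$ by the multiplier $i\rho/(-|\rho|^2+2ik\cdot\rho)$. The contribution of $|\rho|\ge1$ to $\|\nabla h\|$ is $O(\|f_2\|+\|u\|)$. For $|\rho|\le1$, the change of variable $\xi'=k\cdot\rho$ gives
$$\sup_{0<|\eta|\le1}\int_{-1}^1\frac{|\rho|^2\,d\xi}{|\rho|^4+4(k\cdot\rho)^2}
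\lesssim\sup_{0<|\eta|\le1}\int_{-2}^2\frac{\xi'^2+\eta^2}{\xi'^2+\eta^4}\,d\xi'\lesssim1\,.$$
Moreover, $\|\sup_\xi|\hat f_2|\|_{L^2_\eta}\lesssim\|f_2\|_\mY$ by the Minkowski inequality, and the same holds for $u$. Thus we obtain a real curl-free field $\nabla h$ with $\|\nabla h\|\lesssim\|f\|_\mY$.

By \eqref{eq:D1}--\eqref{eq:D3}, a solution is given by
$$\nu=h+\tilde\nu\,,\qquad \tilde\nu=\mu_k^{-1}(u+i\alpha\chi_-+i\bD h)\,.$$
We have $\|\tilde\nu\|\lesssim\|f\|_\mY$ and $\Im\nu=\Im\tilde\nu$. Since $D\tilde\nu=f-2iB\Im\tilde\nu-Dh$, we also have $\|\nabla\tilde\nu\|\lesssim\|f\|_\mY$.
\end{proof}

\begin{proposition}\label{prop:Jost0}
If $g_0\in C_0^\infty(\R^2)$ and $\|g_0\|_\mY$ is sufficiently small, then there is a Jost solution for $Q+g_0$ with $\|\nabla\nu\|+\|w\|\lesssim\|g_0\|_\mY$.
\end{proposition}
\begin{proof}
Let $\mathcal G:\mY\to H^1$ be the map $f\mapsto\Im\nu$ of Lemma~\ref{lem:linear}, and let $\mathcal N(w)=B(e^{-2iw}-1+2iw)$. Since $H^1\subset L^4\cap L^2_xL^4_y$,
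$$\|\mathcal N(w)-\mathcal N(w')\|_\mY\lesssim(\|w\|_{H^1}+\|w'\|_{H^1})\|w-w'\|_{H^1}\,.$$
By the contraction principle, for small $f\in\mY$ the equation $w=\mathcal G(\mathcal N(w)+f)$ has a unique small solution $w(f)$. It is Lipschitz in $f$, and $\|w(f)\|_{H^1}\lesssim\|f\|_\mY$.

The closed convex set $\{f\in\mY\mid|f|\le|g_0|\}$ is mapped into itself by $f\mapsto g_0(\bar\mu_k/\mu_k)e^{-2iw(f)}$. Every bounded sequence in $H^1$ has a subsequence that converges almost everywhere. Hence this map is continuous and compact by dominated convergence. The Schauder theorem gives a fixed point, and Lemma~\ref{lem:linear} gives a solution of \eqref{eq:nu} with the stated bound.

Finally, if $w\in H^n$ with $n\ge1$, then \eqref{eq:nu} shows that $D\nu\in H^n$. Hence $\nabla\nu\in H^n$ and $w\in H^{n+1}$. By induction, \eqref{eq:Jostdef} holds.
\end{proof}

\section{Time evolution of Jost solutions}
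\label{sec:time}
We cannot repeat Proposition~\ref{prop:Jost0} at later times, because $g(t)$ need not be small and need not belong to $\mY$. Instead we use the Lax pair. No smallness is needed in this section.

\begin{proposition}\label{prop:Jostt}
Let $g\in C^1([0,T];H^\infty)$ be a solution of \eqref{eq:g}, and let $\Psi_k(0)e^{\nu^0}$ be a Jost solution for $q(0)$. Then for every $t\in[0,T]$, there is a Jost solution $\Psi_k(t)e^{\nu(t)}$ for $q(t)$ such that $\nu(t)-\nu^0\in H^\infty$.
\end{proposition}
\begin{proof}
Consider linear equations of the form
\begin{equation}\label{eq:class}
\pd_tu=iPu+\mathbf V\cdot\nabla u+\mathbf W\cdot\nabla\bar u+A_1u+A_2\bar u+f\,,
\end{equation}
where $\mathbf V$ is real, the coefficients are continuous in $t$ with values in $C_b^\infty(\R^2)$, and $f\in C([0,T];H^\infty)$. Since
$$\int\bar u\,\mathbf W\cdot\nabla\bar u=-\frac12\int(\dv\mathbf W)\bar u^2\,,$$
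the energy estimates in $H^n$ lose no derivative. By the usual regularization argument, \eqref{eq:class} has a unique solution in $C^1([0,T];H^\infty)$ for every datum in $H^\infty$.

Equation \eqref{eq:B} is not of this form, so we modify it by terms that vanish on solutions of \eqref{eq:Dirac}. Let $\nu^0=\sigma^0+iw^0$ and
$$\ell=k\cdot\bx+\omega_kt+\sigma^0\,,\qquad \lambda=D\ell\,,\qquad r=D\psi-q\bar\psi\,.$$
We solve
\begin{equation}\label{eq:Bmod}
\pd_t\psi=\mB\psi-\bar aDr+4\bar a\lambda r
=iP\psi+aU\psi+2\bar aqD\bar\psi+4\bar a\lambda r\,.
\end{equation}
Put $\psi=e^\ell\mu$. The first order terms in the equation for $\mu$ that do not involve $\bar\mu$ are
\begin{equation}\label{eq:real}
(2a\bar\lambda\bD-2\bar a\lambda D)\mu+4\bar a\lambda D\mu=(2a\bar\lambda\bD+2\bar a\lambda D)\mu\,,
\end{equation}
and the right hand side is a real vector field applied to $\mu$. Hence $\mu$ satisfies an equation of the form \eqref{eq:class} with $f=0$.

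Write $\mu=\mu_k(x-vt)+u$. By Lemma~\ref{lem:Jost}, $\Psi_k$ solves \eqref{eq:Bmod} with $q=q_*$, whatever $\lambda$ is. Also, $e^{\sigma^0}$ is real and independent of $t$. Thus every term in the source of the equation for $u$ contains one of $g$, $U-2(1-|q_*|^2)$, $\nabla\sigma^0$ or their derivatives, and the source belongs to $C([0,T];H^\infty)$. We obtain $u\in C^1([0,T];H^\infty)$ with $u(0)=\mu_k(e^{iw^0}-1)$.

By Lemma~\ref{lem:compat} and \eqref{eq:Bmod},
$$\pd_tr=iPr+4\bar a\lambda Dr+2aq\bD\bar r+\text{terms of order zero in $r$ and $\bar r$}\,.$$
By \eqref{eq:real} again, $e^{-\ell}r$ satisfies an equation of the form \eqref{eq:class} with $f=0$. It belongs to $C^1([0,T];H^\infty)$ and vanishes at $t=0$. Hence $r=0$, and $\psi(t)$ solves \eqref{eq:Dirac}.

It remains to show that $\psi(t)$ has no zeros. We use the similarity principle \cite[Chapter~III]{Vekua}: a smooth function with $|D\psi|\le C|\psi|$ on a closed disk is the product of a holomorphic function and the exponential of a continuous function. Consequently, if $\psi$ does not vanish on the boundary circle, its winding number there is the number of its zeros inside. Since $\mu/\mu_k(x-vt)\to1$ at infinity and $\mu_k$ has no zeros, the winding number of $\psi(t)$ on every large circle is $0$. Thus $\psi(t)$ has no zeros. The branch of $\log(\mu/\mu_k(x-vt))$ that tends to $0$ at infinity belongs to $H^\infty$, and we take $\nu(t)=\sigma^0+\log(\mu/\mu_k(x-vt))$.
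\end{proof}

\section{A nonnegative conserved quantity}
\label{sec:conserved}
Let $\psi_j=\Psi_{k_j}(t)e^{\nu_j}$, $\nu_j=\sigma_j+iw_j$ $(j=1,2)$, be Jost solutions for $q=q_*(t)+g$. We use the variables \eqref{eq:Miura} with the branches of Lemma~\ref{lem:profile}, so that
$\Theta=\Theta_*(x-vt)+w_1-w_2$. Let
$$e=\frac{1+b}2|DF_1|^2+\frac{1-b}2|DF_2|^2\,.$$
This density can be written in two ways. Since $|DF_j+k_j|=|q|$,
\begin{equation}\label{eq:e1}
e=|q|^2-1-(1+b)\Re(\bar k_1DF_1)-(1-b)\Re(\bar k_2DF_2)\,,
\end{equation}
which is the mass density plus a divergence. By \eqref{eq:DF}, we also have
\begin{equation}\label{eq:e2}
e=|p-\cos\Theta-ib\sin\Theta|^2+(1-b^2)\sin^2\Theta\,.
\end{equation}
The integral of $e$ is infinite, because $\Theta$ runs from $0$ to $\pi$ on every horizontal line. We remove the contribution of this kink by subtracting a divergence. Let
$$\Omega=\{(x,y)\mid0<\Theta<\pi\}\,,\qquad \Theta^\flat=\min\{\max\{\Theta,0\},\pi\}\,.$$
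On $\Omega$, put $\delta=p-\sfp(\Theta)$. We define
\begin{equation}\label{eq:E}
\mE=\begin{cases}
\displaystyle|\delta+sJ\pd_yZ|^2+\frac{1-b^2}{4R^2}|\pd_yZ|^2&\text{on $\Omega$,}\\[1mm]
e&\text{on $\R^2\setminus\Omega$.}
\end{cases}
\end{equation}

\begin{lemma}\label{lem:squares}
Let $H_1$, $H_2$ and $H_3$ be primitives on $[0,\pi]$ of $J\Lambda$, $J\Re V$ and $J$, respectively, and let
$$\mathbf N=\bigl(H_1(\Theta^\flat)+H_3(\Theta^\flat)\pd_yS\,,\ H_2(\Theta^\flat)-H_3(\Theta^\flat)\pd_xS\bigr)\,.$$
Then $e=\mE+\dv\mathbf N$ almost everywhere.
\end{lemma}
\begin{proof}
The field $\mathbf N$ is locally Lipschitz. Almost everywhere outside $\Omega$, we have $\nabla\Theta^\flat=0$, and hence $\dv\mathbf N=0$. On $\Omega$,
\begin{equation}\label{eq:divN}
\dv\mathbf N=J\Lambda\Theta_x+J(\Re V)\Theta_y+J(\Theta_xS_y-\Theta_yS_x)\,.
\end{equation}
By \eqref{eq:DF} and \eqref{eq:V}, we have $DZ=V-2is\delta$ on $\Omega$. That is,
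\begin{equation}\label{eq:Zx}
Z_x-V=-i(2s\delta+Z_y)\,.
\end{equation}
The imaginary part of \eqref{eq:Zx} is $-2s\Re\delta=\Theta_x+S_y-\Lambda$. We insert this and $p-\cos\Theta-ib\sin\Theta=\delta-sJ\Lambda$ into \eqref{eq:e2} and obtain
$$e=|\delta|^2+J\Lambda(\Theta_x+S_y)-J(1-s^2J)\Lambda^2+(1-b^2)\sin^2\Theta\,.$$
The last two terms cancel by \eqref{eq:J}.

Next, we multiply \eqref{eq:Zx} by $\bar Z_y$ and take the imaginary part. This gives
$$\Lambda S_y=(\Theta_xS_y-\Theta_yS_x)+(\Re V)\Theta_y+2s\Re(\delta\bar Z_y)+|Z_y|^2\,.$$
Together with \eqref{eq:divN}, it follows that
$$e-\dv\mathbf N=|\delta|^2+2sJ\Re(\delta\bar Z_y)+J|Z_y|^2
=|\delta+sJZ_y|^2+J(1-s^2J)|Z_y|^2\,.$$
By \eqref{eq:J}, the right hand side is $\mE$.
\end{proof}

For the soliton itself, $\Omega=\R^2$, $\delta=0$ and $Z_y=0$ by Lemma~\ref{lem:profile}, so that $\mE=0$. In general, $\mE$ is quadratic in the perturbation.

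\begin{lemma}\label{lem:upper}
We have $\mE\lesssim|g|^2+\sum_{j=1,2}(|w_j|^2+|\nabla\nu_j|^2)$.
\end{lemma}
\begin{proof}
Let $W=|w_1|+|w_2|$, and write $\Theta_*$ for $\Theta_*(x-vt)$. Then $|\Theta-\Theta_*|\le W$, and $p-\sfp(\Theta_*)=O(|g|+W)$ by Lemma~\ref{lem:profile}. On $\Omega$, we thus have $\delta=O(|g|+W)$ and $Z_y=\pd_y(\nu_1-\nu_2)$. Outside $\Omega$, one of the points $0$ and $\pi$ lies between $\Theta$ and $\Theta_*$. Hence $|\sin\Theta|+\sin\Theta_*\le W$ there. The bound now follows from \eqref{eq:e2}, because $\sfp(\Theta_*)-\cos\Theta_*-ib\sin\Theta_*=O(\sin\Theta_*)$.
\end{proof}

\begin{proposition}\label{prop:conserved}
Let $g\in C^1([0,T];H^\infty)$ be a solution of \eqref{eq:g}, and let $\psi_1(t)$ and $\psi_2(t)$ be given by Proposition~\ref{prop:Jostt}. Then $\int_{\R^2}\mE(t)\,dxdy$ is finite and does not depend on $t$.
\end{proposition}
\begin{proof}
Finiteness follows from Lemma~\ref{lem:upper}. Let $\mathbf N_*(t)$ be the field $\mathbf N$ of the soliton. We apply \eqref{eq:e1} and Lemma~\ref{lem:squares} to $q$ and to $q_*$ and subtract. The result is
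$$\mE=|q|^2-|q_*|^2-(1+b)\Re(\bar k_1D\nu_1)-(1-b)\Re(\bar k_2D\nu_2)-\dv(\mathbf N-\mathbf N_*)\,.$$
At each time, $|\mathbf N-\mathbf N_*|\lesssim\sum_j(|w_j|+|\nabla\nu_j|)\in L^2$. By Proposition~\ref{prop:Jostt}, $\nu_j(t)-\nu_j(0)\in L^2$. Finally, write $P=\dv\mathbf P\nabla$ with a constant real symmetric matrix $\mathbf P$. Since $\Phi$ is real,
$$\pd_t(|q|^2-|q_*|^2)=-2\dv\Im(\bar q\,\mathbf P\nabla q-\bar q_*\mathbf P\nabla q_*)\,,$$
and the flux belongs to $C([0,T];L^2)$. Altogether, $\mE(t)-\mE(0)=\dv\mathbf B$ with $\mathbf B\in L^2(\R^2)$.

Let $\chi\in C_0^\infty(\R^2)$ be equal to $1$ near the origin, and let $\chi_n=\chi(\cdot/n)$. Then $\|\nabla\chi_n\|$ does not depend on $n$, and $\nabla\chi_n\to0$ weakly in $L^2$. Therefore
$\int(\mE(t)-\mE(0))=-\lim_{n\to\infty}\int\nabla\chi_n\cdot\mathbf B=0$.
\end{proof}

\section{Modulations of the phase and of the crest}
\label{sec:modulation}
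In this section $t$ is fixed, and we keep the notation of Section~\ref{sec:conserved}. Let $M=(\int\mE)^{1/2}$.

\begin{proposition}\label{prop:coercive}
There exists $\eps_1>0$, depending only on $\kappa$, such that if $M\le\eps_1$, then
$$\|q-e^{i\varphi}Q(x-X(y))\|+\|\nabla\varphi\|+\|X'\|\lesssim M$$
for some real $\varphi\in H^1_{loc}(\R^2)$ and $X\in H^1_{loc}(\R)$.
\end{proposition}
The proof uses the following fact about approximate kinks.

\begin{lemma}\label{lem:kink}
Let $u:\R\to[0,\pi]$ be locally absolutely continuous, with $u(-\infty)=0$ and $u(\infty)=\pi$. If $f=u'-\Lambda(u)$ is sufficiently small in $L^2(\R)$, then $\|u-\Theta_*(\cdot-X)\|\lesssim\|f\|$ for some $X\in\R$.
\end{lemma}
\begin{proof}
After a translation, we may assume that $u(0)=\Theta_*(0)$. Then $z=u-\Theta_*$ satisfies $z'=\Lambda(u)-\Lambda(\Theta_*)+f$ and $z(0)=0$. Since $\Lambda'(\pi)<0$, there are positive constants $\rho$, $c_0$ and $x_0$ such that $\Lambda'\le-c_0$ on $[\pi-2\rho,\pi]$ and $\Theta_*\ge\pi-\rho$ on $[x_0,\infty)$. On $[0,x_0]$, the Gronwall inequality gives $|z|\lesssim\|f\|$. For $x\ge x_0$, we have $(z^2)'\le-c_0z^2+f^2/c_0$ as long as $|z|\le\rho$. If $\|f\|$ is small, this condition persists, and $\int_0^\infty z^2\lesssim\|f\|^2$. The half line $x\le0$ is treated in the same way, using $\Lambda'(0)>0$.
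\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coercive}]
By \eqref{eq:E} and \eqref{eq:Zx}, we have $|\delta|+|Z_y|+|Z_x-V|\lesssim\mE^{1/2}$ on $\Omega$. Outside $\Omega$, both $\nabla\Theta^\flat$ and $\Lambda(\Theta^\flat)$ vanish almost everywhere. Hence
\begin{equation}\label{eq:Theta}
|\pd_x\Theta^\flat-\Lambda(\Theta^\flat)|+|\pd_y\Theta^\flat|\lesssim\mE^{1/2}\quad\text{a.e.\ on $\R^2$.}
\end{equation}

We begin with the phase. Let $G=F_1-\mathsf F(\Theta^\flat)$ and $\varphi=2\Im G$. Applying \eqref{eq:DF} and \eqref{eq:Miura} to the soliton, we have on $(0,\pi)$
\begin{equation}\label{eq:FQ}
\mathsf F'\Lambda=k_1(\sfp e^{-i\Theta}-1)\,,\qquad
\mathsf Q=k_1e^{2i\Im\mathsf F}\,\sfp e^{-i\Theta}\,.
\end{equation}
On $\Omega$, it follows from \eqref{eq:DF} and \eqref{eq:FQ} that
$DG=k_1e^{-i\Theta}\delta-\mathsf F'(\Theta)(D\Theta-\Lambda(\Theta))$.
Outside $\Omega$, we have $DG=DF_1=O(e^{1/2})$. Thus $\|DG\|\lesssim M$.

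The function $G-\nu_1-\omega_{k_1}t=\mathsf F(\Theta_*(x-vt))-\mathsf F(\Theta^\flat)$ belongs to $L^2$, and so does its image under $D$. Hence $\nabla G\in L^2$, and
\begin{equation}\label{eq:phase}
\|\nabla\varphi\|\le2\|\nabla G\|=2\|DG\|\lesssim M\,.
\end{equation}
We have $q=e^{2i\theta_1}(k_1+DF_1)=k_1e^{2i\theta_1}pe^{-i\Theta}$. We compare this with the second identity in \eqref{eq:FQ}, which extends to the endpoints, where $\sfp e^{-i\Theta}=1$. It follows that $|q-e^{i\varphi}\mathsf Q(\Theta^\flat)|$ equals $|\delta|$ on $\Omega$ and $|DF_1|$ outside $\Omega$. Therefore
\begin{equation}\label{eq:qQ}
\|q-e^{i\varphi}\mathsf Q(\Theta^\flat)\|\lesssim M\,.
\end{equation}

Next, we locate the crest. For $n\in\mathbb Z$, let $M_n^2=\int_n^{n+2}\int_\R\mE\,dxdy$. For every $y$, the function $\Theta^\flat(\cdot,y)$ has the limits $0$ and $\pi$, because $w_j\in H^\infty$. By \eqref{eq:Theta} and Lemma~\ref{lem:kink}, there exist $y_n\in[n,n+1]$ and $X_n\in\R$ such that
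$\|\Theta^\flat(\cdot,y_n)-\Theta_*(\cdot-X_n)\|\lesssim M_n$. Using the bound for $\pd_y\Theta^\flat$ in \eqref{eq:Theta}, we obtain
$$\sup_{n\le y\le n+2}\|\Theta^\flat(\cdot,y)-\Theta_*(\cdot-X_n)\|_{L^2(\R)}\lesssim M_n\,.$$
Since $\|\Theta_*(\cdot-h)-\Theta_*\|\gtrsim\min\{|h|,1\}$ and $M$ is small, this implies $|X_{n+1}-X_n|\lesssim M_n+M_{n+1}$. Let $X$ be the piecewise linear function with $X(n)=X_n$. Summing the squares over $n$, we get
$$\|X'\|_{L^2(\R)}+\|\Theta^\flat-\Theta_*(x-X(y))\|_{L^2(\R^2)}\lesssim M\,.$$
As $\mathsf Q$ is Lipschitz, the proposition follows from this, \eqref{eq:phase} and \eqref{eq:qQ}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:plane}}
\label{sec:proof}
Estimate \eqref{eq:main} does not bound $\|g(t)\|$, so global existence needs a further argument. The next lemma shows that the part of $g(t)$ which is not small is bounded and regular.

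\begin{lemma}\label{lem:split}
Suppose that $g(t)\in L^2$ and that the left hand side of \eqref{eq:main} is at most $1$. Then $g_1=e^{i\varphi}Q(x-X(y))-q_*(t)$ satisfies $|g_1|\le2$ and $\|g_1\|_{H^1}\lesssim1+\|g(t)\|$.
\end{lemma}
\begin{proof}
Clearly $|g_1|\le2$ and $\|g_1\|\le1+\|g(t)\|$. Let $z=x-vt$ and $h(y)=X(y)-vt$. Since $Q'=1-|Q|^2$,
\begin{equation}\label{eq:Q'}
|Q'(z-h)-Q'(z)|\le2|g_1|\,.
\end{equation}
Hence $\min\{|h(y)|,1\}\lesssim\|g_1(\cdot,y)\|_{L^2(\R)}$. For $1\le z\le2$, $|Q(z)|$ is bounded from below, and the identity
$(e^{i\varphi}-1)Q(z)=g_1-e^{i\varphi}(Q(z-h)-Q(z))$
gives $|e^{i\varphi}-1|\lesssim|g_1|+\min\{|h|,1\}$. We apply the inequality $\|Q'f\|_{L^2(\R)}\lesssim\|f\|_{L^2(1,2)}+\|f'\|_{L^2(\R)}$ on each horizontal line and obtain
$$\|(e^{i\varphi}-1)Q'(z)\|\lesssim\|g_1\|+\|\nabla\varphi\|\,.$$
The lemma follows from this, \eqref{eq:Q'} and
$$|\nabla g_1|\le|\nabla\varphi|+|X'|\,Q'(z-h)+|e^{i\varphi}Q'(z-h)-Q'(z)|\,.\qedhere$$
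\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We consider $t\ge0$. Negative times are treated in the same way.

First, let $g_0\in C_0^\infty(\R^2)$ and let $\eps=\|g_0\|_\mY$ be small. By Lemma~\ref{lem:local}, the solution belongs to $C^1([0,T];H^\infty)$ for every $T$ less than the maximal existence time. Proposition~\ref{prop:Jost0} and Lemma~\ref{lem:upper} give Jost solutions at $t=0$ with $\int\mE(0)\lesssim\eps^2$. By Propositions~\ref{prop:Jostt}, \ref{prop:conserved} and \ref{prop:coercive}, estimate \eqref{eq:main} holds as long as the solution exists.

We show that the solution is global. For $0<\tau\le1$, we have
\begin{equation}\label{eq:lowhigh}
\|e^{itP}f\|_{L^4([0,\tau]\times\R^2)}\lesssim\tau^{1/4}\|f\|_{L^4}+\tau^{1/2}\|\nabla f\|\,.
\end{equation}
Indeed, split $f$ by a smooth cutoff at the frequency $\tau^{-1/2}$. On the low frequencies, $e^{itP}$ is a convolution with a kernel that is bounded in $L^1$ for $0\le t\le\tau$. On the high frequencies, we use the Strichartz estimate \eqref{eq:Str}.

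Let $t_0=0$. Suppose that the solution exists up to $t_n$, and put
$$K_n=1+\|g(t_n)\|\,,\qquad \tau_n=c_1K_n^{-2}\,,\qquad t_{n+1}=t_n+\tau_n\,,$$
where $c_1$ is a small constant. By \eqref{eq:main} and Lemma~\ref{lem:split}, $g(t_n)=g_1+g_2$ with $\|g_2\|\lesssim\eps$, $\|g_1\|_{L^4}\lesssim K_n^{1/2}$ and $\|\nabla g_1\|\lesssim K_n$. Hence \eqref{eq:lowhigh} and \eqref{eq:Str} give
$$\|e^{itP}g(t_n)\|_{L^4([0,\tau_n]\times\R^2)}\lesssim\eps+c_1^{1/4}\,.$$
If $\eps$ and $c_1$ are small, Lemma~\ref{lem:local} extends the solution to $I_n=[t_n,t_{n+1}]$, with $\|g\|_{L^4(I_n\times\R^2)}\lesssim1$ and $\|g\|_{L^\infty(I_n;L^2)}\lesssim K_n$.

The operator $P\Delta^{-1}$ preserves real functions. Therefore only the factor $q_*$ on the right hand side of \eqref{eq:g} contributes to the change of $\|g\|^2$, and
$$\frac{d}{dt}\|g\|^2\lesssim\|g\|\bigl(\|g\|+\|g\|_{L^4}^2\bigr)\,.$$
Integrating over $I_n$, we obtain $K_{n+1}\le K_n+C(\tau_nK_n+\tau_n^{1/2})\le K_n+C/K_n$. Thus $K_n^2\lesssim1+n$ and $\tau_n\gtrsim(1+n)^{-1}$, so that $t_n\to\infty$. The solution is global, and for every $T>0$,
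\begin{equation}\label{eq:uniform}
\|g\|_{L^\infty([0,T];L^2)}+\|g\|_{L^4([0,T]\times\R^2)}\le C_T\,,
\end{equation}
where $C_T$ does not depend on $g_0$.

Finally, let $g_0\in\mY$ be small, and choose $g_0^n\in C_0^\infty(\R^2)$ converging to $g_0$ in $\mY$. By \eqref{eq:uniform} and the Lipschitz estimate in Lemma~\ref{lem:local}, the corresponding solutions converge in $C([0,T];L^2)\cap L^4([0,T]\times\R^2)$ for every $T$. The limit is the unique solution with datum $g_0$.

Fix $t$, and let $\varphi^n$ and $X^n$ be the functions in \eqref{eq:main} for $g^n(t)$. After adding multiples of $2\pi$, the sequence $\varphi^n$ is bounded in $H^1_{loc}$. We have $|X^n(y)-X^n(0)|\lesssim|y|^{1/2}$, and $Q'(x-X^n(y))-Q'(x-vt)$ is bounded in $L^2(\R^2)$ by \eqref{eq:Q'} and \eqref{eq:uniform}. Hence $X^n(0)$ is bounded. Along a subsequence, $\varphi^n$ and $X^n$ converge weakly in $H^1_{loc}$ and almost everywhere. Estimate \eqref{eq:main} passes to the limit by lower semicontinuity.
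\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Replacing $q$ by $-q$, we may assume that $q_*=Q\equiv-1$. We use a single Jost solution with $k=1$ and $\mu_k=2i$. Lemma~\ref{lem:Jost} and \eqref{eq:D1} remain true, and \eqref{eq:D2} is replaced by $\mL u=(\pd_x+2)u+i\pd_yu$. No secular condition arises, so Lemma~\ref{lem:linear} holds with $\alpha=0$ and $u=(\pd_x+2)^{-1}\Re\tilde f$. The proofs of Propositions~\ref{prop:Jost0} and \ref{prop:Jostt} are unchanged.

Let $F=\log\psi-x$ and $\varphi=2\Im F$. Then $\nabla F=\nabla\nu$, $q=e^{i\varphi}(1+DF)$ and $|DF|^2=|q|^2-1-2\Re D\nu$. As in Proposition~\ref{prop:conserved}, $\|DF\|$ is conserved. Hence, for smooth data,
$$\|q(t)-e^{i\varphi}\|+\|\nabla\varphi\|\le3\|DF(t)\|=3\|DF(0)\|\lesssim\|g_0\|_\mY\,.$$
The conclusion of Lemma~\ref{lem:split} is obvious for $g_1=e^{i\varphi}+1$. Global existence and the passage to rough data follow as before.
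\end{proof}

\appendix
\section{The Lax pair}
\label{ap:Lax}
\begin{lemma}\label{lem:compat}
Let $q$ be a smooth solution of \eqref{eq:DSP} and \eqref{eq:U}. If $\pd_t\psi=\mB\psi+f$, then $r=D\psi-q\bar\psi$ satisfies
$$\pd_tr=a\bigl(\bD^2r+Ur+q\bD\bar r+2(\bD q)\bar r\bigr)+Df-q\bar f\,.$$
\end{lemma}
\begin{proof}
We have $\pd_tq=a(\bD^2q+Uq)-\bar a(D^2q+\bar Uq)$ and
$$\pd_tr=D(\mB\psi)-q\overline{\mB\psi}-(\pd_tq)\bar\psi+Df-q\bar f\,.$$
In the first three terms, the coefficient of $\bar a$ is
$$D\bigl(qD\bar\psi-(Dq)\bar\psi\bigr)-q(D^2\bar\psi+\bar U\bar\psi)+(D^2q+\bar Uq)\bar\psi=0\,.$$
The coefficient of $a$ is
$$D(\bD^2\psi+U\psi)-|q|^2\bD\psi+q(\bD\bar q)\psi-(\bD^2q+Uq)\bar\psi\,.$$
After the substitutions $D\psi=r+q\bar\psi$ and $\bD\bar\psi=\bar r+\bar q\psi$, it becomes
$$\bD^2r+Ur+q\bD\bar r+2(\bD q)\bar r+(DU+2\bD|q|^2)\psi\,.$$
The last term vanishes by \eqref{eq:U}.
\end{proof}

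\begin{proof}[Proof of Lemma~\ref{lem:Jost}]
Write $\mu=\mu_k$. By \eqref{eq:Q},
$$\mu'+k\mu=i(1-Q'-kQ)=i(|Q|^2-kQ)=Q\bar\mu\,,$$
which is \eqref{eq:Dirac}. For the soliton, $U=2Q'$. Using $kQ\bar\mu=k\mu'+k^2\mu$ and \eqref{eq:Q}, we find that $e^{-k\cdot\bx-\omega_kt}(\mB-\omega_k)\Psi_k$ equals
\begin{multline*}
a(\mu''+2\bar k\mu'+2Q'\mu)+\bar a(Q\bar\mu'+k\mu'-Q'\bar\mu)\\
=iQ'(Q-\bar Q)(\bar a-a)=2i\beta\kappa Q'=-v\mu'\,.
\end{multline*}
This is \eqref{eq:B}.
\end{proof}

\section{Local well-posedness}
\label{ap:local}
The operator $P$ is a rotation of $\pd_x^2-\pd_y^2$, so $\|e^{itP}\|_{L^1\to L^\infty}\lesssim|t|^{-1}$. Hence every solution of $i\pd_tu+Pu=f$ on $I=[t_0,t_0+\tau]$ satisfies the Strichartz estimate
\begin{equation}\label{eq:Str}
\|u\|_{L^\infty(I;L^2)}+\|u\|_{L^4(I\times\R^2)}\lesssim\|u(t_0)\|+\|f\|_{L^1(I;L^2)+L^{4/3}(I\times\R^2)}\,.
\end{equation}
See \cite{GS,KT}. The following lemma is the standard $L^2$-critical local theory \cite{GS}, with lower order terms coming from $q_*$.

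\begin{lemma}\label{lem:local}
There exists $\eta_0>0$ such that if
$$\tau(1+\|g(t_0)\|)\le\eta_0\,,\qquad \|e^{itP}g(t_0)\|_{L^4([0,\tau]\times\R^2)}\le\eta_0\,,$$
then \eqref{eq:g} has a solution in $C(I;L^2)\cap L^4(I\times\R^2)$ with $\|g\|_{L^4(I\times\R^2)}\lesssim\eta_0$ and $\|g\|_{L^\infty(I;L^2)}\lesssim1+\|g(t_0)\|$. If $g(t_0)\in H^\infty$, then $g\in C^1(I;H^\infty)$.

Moreover, any two solutions in $C([0,T];L^2)$ whose norms in $L^4([0,T]\times\R^2)$ are at most $A$ satisfy
$$\|g-\tilde g\|_{L^\infty([0,T];L^2)\cap L^4([0,T]\times\R^2)}\le C(T,A)\|g(0)-\tilde g(0)\|\,.$$
\end{lemma}
\begin{proof}
Write \eqref{eq:g} as $i\pd_tg+Pg=f(g)$. The operator $P\Delta^{-1}$ is bounded on $L^2$ and on $L^4$, and $|q_*|\le1$. We estimate the linear and quadratic terms of $f$ in $L^1(I;L^2)$ and the cubic term in $L^{4/3}(I\times\R^2)$. If $g$ and $\tilde g$ have $L^4$-norms at most $A$ on $I$, then
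$$\|f(g)-f(\tilde g)\|_{L^1L^2+L^{4/3}}\lesssim\tau\|g-\tilde g\|_{L^\infty L^2}+(\tau^{1/2}A+A^2)\|g-\tilde g\|_{L^4}\,.$$
By \eqref{eq:Str}, the Duhamel map is a contraction on the set where $\|g\|_{L^4}\le C_0\eta_0$ and $\|g\|_{L^\infty L^2}\le\|g(t_0)\|+C_0\eta_0$, provided $C_0$ is large and $\eta_0$ is small. The Lipschitz estimate follows from the same inequality, after dividing $[0,T]$ into short intervals on which both $L^4$-norms are small.

Finally, all derivatives of $q_*$ are bounded. A derivative of order $n$ of $f(g)$ consists of terms that are linear in the $n$-th derivatives of $g$, which are estimated as above, and of terms that contain only lower derivatives. Induction on $n$ gives the persistence of regularity.
\end{proof}

\end{document}
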